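\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\nor}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title[Sharp isoperimetric and uncertainty inequalities]{Sharp isoperimetric and uncertainty inequalities on groups and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all homogeneous Riemannian and sub-Riemannian manifolds whose metric balls solve the isoperimetric problem: they are the Euclidean spaces, the round spheres, the real hyperbolic spaces and the Damek--Ricci spaces. The main step is the solution of the isoperimetric problem on every Damek--Ricci space, by a second variation argument that needs no rotational symmetry. On symmetric spaces of non-compact type and arbitrary rank, we find the best constant in the isoperimetric inequality governed by volume growth, and we deduce sharp uncertainty inequalities.
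\end{abstract}

\maketitle

\section{Introduction}

This article asks how precisely the volume growth of a homogeneous space controls its isoperimetry. Let $M$ be a non-compact unimodular homogeneous space with invariant measure $\mu$. Let $\Gamma(r)$ be the measure of a ball of radius $r$, and let $\nor{\partial E}$ be the perimeter of $E\subseteq M$. An argument of Coulhon and Saloff-Coste \cite{CS} gives the \emph{weak isoperimetric inequality}
\begin{equation}\label{weak}
\mu(E)\le C\,r\nor{\partial E}\qquad\text{whenever }\mu(E)\le\Gamma(r).
\end{equation}
Dall'Ara and Trevisan \cite{DT} derived from it a family of uncertainty inequalities, of which a typical member is
\begin{equation}\label{model}
\nor{f}_2^2\le C\nor{\nabla f}_2\nor{wf}_2 .
\end{equation}
Here $w\geq0$ is any Borel function that is \emph{admissible}, meaning that $\mu(w\le r)\le\Gamma(r)$ for all $r\ge0$.

They point out two shortcomings of \eqref{weak}. It compares $E$ with a ball without telling whether balls are optimal. And its constant does not improve with the dimension $N$, although in $\R^N$ one can take $C=1/N$. Our results address both points. They are stated precisely in Section \ref{setting}, and informally they read as follows.
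\begin{enumerate}[(i)]
\item On every Damek--Ricci space, the sets of least perimeter for their measure are exactly the balls.
\item Apart from these spaces and the three classical geometries, there is no homogeneous Riemannian or sub-Riemannian manifold in which all balls are optimal.
\item On every symmetric space of non-compact type, the best constant is $1/N$ in \eqref{weak} and $2/N$ in \eqref{model}.
\end{enumerate}

\subsection{Examples}
The Damek--Ricci spaces \cite{DR} are solvable extensions of the groups of Heisenberg type. They include the complex and quaternionic hyperbolic spaces and the octonionic hyperbolic plane. The others, infinitely many and starting in dimension $7$, are not symmetric, and their isotropy groups are not transitive on geodesic spheres.

Statement (ii) applies, for instance, to every non-abelian Carnot group and to the sub-Riemannian spheres $S^{2n-1}\subseteq\mathbb C^n$, $n\geq2$. In a Carnot group all balls are equivalent under dilations and translations, so none of them is optimal. Statement (iii) covers spaces of higher rank such as $SL_n(\R)/SO(n)$.

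\subsection{Comments on the proof technique}
Let $(r,\theta)$ be polar coordinates around a point $o$, and let $\nu$ be the unit normal of a minimizer. We test the second variation of the perimeter on the $N$ components of $\ip{\nabla r}{\nu}\,\theta$. For a suitable $o$ they all have mean zero. Since $\Delta r$ is a function of $r$, the sum of the $N$ second variations can be rewritten as an integral that does not involve the second fundamental form. Its integrand is negative wherever $\nu\neq\pm\nabla r$, and this forces the minimizer to be a ball.

Balancing test functions by the choice of a centre goes back to Hersch \cite{Her}. It was combined with the second variation by Frank and Lieb \cite{FL} on the Heisenberg group and by Yang \cite{Ya} on groups of Heisenberg type. Stability was used to characterize spheres in constant curvature by Barbosa, do Carmo and Eschenburg \cite{BCE}.

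Statement (ii) rests on Heber's classification of homogeneous harmonic spaces \cite{Heb} and on the gap between geodesic and Hausdorff dimension found in \cite{ABR}. For (iii) we run the transport argument of Knothe and Gromov \cite{Kn,Gr} on the Iwasawa group, with a target density adapted to the modular function.

\subsection{Comparison with the existing literature}
In constant curvature, the optimality of balls is classical. For the other hyperbolic spaces it is the conjecture attributed to Gromov and Ros; see \cite{Si} for a result under symmetry assumptions. To the best of our recollection, a proof for these rank one symmetric spaces, which also sums second variations along radial deformations, was announced by D.~Kalaj in 2026. We could not consult it, and we claim no priority for the symmetric case or for that general strategy. We know of no earlier solution on a non-symmetric Damek--Ricci space, and of no earlier classification as in (ii).

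Monti \cite{Mo} proved that Carnot--Carath\'eodory balls are not optimal in the Heisenberg group. The true minimizers there are identified in recent preprints of Chen, Kao and Lien \cite{CKL}, and those of the Riemannian Heisenberg $3$-space by Espinar and Mira \cite{EM}.

When $w$ is the distance from a point, \eqref{model} with $C=2/N$ is known on all Cartan--Hadamard manifolds (see \cite{Kr}). That proof uses Laplacian comparison and does not apply to general admissible weights. The constant in the discrete version of \eqref{weak} is studied in \cite{ST}.

\subsection{Plan of the paper}
Section \ref{setting} contains the statements. Sections \ref{reduction} and \ref{identity} treat Damek--Ricci spaces, and Section \ref{converse} completes the classification. Sections \ref{rank} and \ref{uncertainty} deal with higher rank and with uncertainty inequalities. Section \ref{final} comments on the constants, and the Appendix handles the singular set of a minimizer.

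Sets that differ by a null set are identified, and $\nor{\cdot}_p$ is the norm of $L^p(\mu)$.

\section{Setting}\label{setting}

\subsection{Standing assumptions and statement of the main results}
Throughout the paper:
\begin{enumerate}[(i)]
\item $M$ is a connected manifold of dimension $N\geq1$;
\item $\mathcal V\subseteq TM$ is a bracket-generating sub-bundle with a fibre metric;
\item a connected Lie group acts transitively on $M$, with compact isotropy subgroups, preserving $\mathcal V$ and its metric.
\end{enumerate}
This is the smooth setting of \cite{DT} without the assumption of unimodularity. The Riemannian case is $\mathcal V=TM$.

We fix an invariant measure $\mu$, equal to the Riemannian volume in the Riemannian case. Balls $B(o,r)$ refer to the Carnot--Carath\'eodory distance $d$, and $\Gamma(r)=\mu(B(o,r))$. The symbol $\nabla$ denotes the horizontal gradient, and $\Delta=\dv\nabla$. The perimeter is
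\[
\nor{\partial E}=\inf\Big\{\liminf_{n}\nor{\nabla f_n}_1:\ f_n\in C_c^\infty(M),\ f_n\to1_E\text{ in }L^1\Big\}.
\]
A set $E$ with $0<\mu(E)<\mu(M)$ is \emph{isoperimetric} if it minimizes the perimeter among the sets of measure $\mu(E)$.

Let $\mathfrak v\oplus\mathfrak z$ be a Lie algebra of Heisenberg type. Thus $\mathfrak v\perp\mathfrak z$ are non-zero Euclidean spaces, $\mathfrak z$ is central, $[\mathfrak v,\mathfrak v]\subseteq\mathfrak z$, and the maps defined by $\ip{J_ZU}{U'}=\ip{Z}{[U,U']}$ satisfy $J_Z^2=-|Z|^2$. Adjoin an orthogonal unit vector $H$ with $\ad H=\frac12$ on $\mathfrak v$ and $\ad H=1$ on $\mathfrak z$. The resulting simply connected group, with its left-invariant metric, is a \emph{Damek--Ricci space}.

\begin{thm}\label{main}
In a Damek--Ricci space, a set is isoperimetric if and only if it is a ball. In particular, $\nor{\partial E}\ge\Gamma'(r)$ whenever $\mu(E)=\Gamma(r)$.
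\end{thm}

\begin{thm}\label{class}
Under the standing assumptions, the following are equivalent.
\begin{enumerate}[(a)]
\item Every ball of radius less than the diameter of $M$ is isoperimetric.
\item $M$ is Riemannian and, up to scaling, it is a Euclidean space, a round sphere, a real hyperbolic space or a Damek--Ricci space.
\end{enumerate}
\end{thm}

\begin{thm}\label{sharpweak}
Let $M$ be a symmetric space of non-compact type or, more generally, a Riemannian product of such spaces, Euclidean spaces and rescaled Damek--Ricci spaces. Then
\begin{equation}\label{sw}
\mu(E)\le\frac rN\nor{\partial E}\qquad\text{whenever }\mu(E)\le\Gamma(r),
\end{equation}
and the constant $1/N$ is optimal. Moreover, $\nor{\partial E}\ge\frac12\Gamma'(r)$ whenever $\mu(E)=\Gamma(r)$.
\end{thm}

\begin{thm}\label{HPW}
Let $M$ be as in Theorem \ref{sharpweak}. For every admissible $w$ and every $f\in C_c^\infty(M)$,
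\begin{align}
\nor f_1^{\alpha+1}&\le\frac{N+\alpha}{N^{\alpha+1}}\nor{\nabla f}_1^\alpha\nor{w^\alpha f}_1&&(\alpha>0),\label{L1}\\
\nor f_p^p&\le\frac pN\nor{\nabla f}_p\big\|w^{\frac1{p-1}}f\big\|_p^{p-1}&&(1<p<\infty).\label{Lp}
\end{align}
Both constants are optimal on each such $M$.
\end{thm}

We add two remarks.
\begin{enumerate}[(i)]
\item Theorem \ref{main} assumes no regularity, symmetry or topological condition, and it holds for all volumes. By the usual coarea argument, it yields the P\'olya--Szeg\H o and Faber--Krahn inequalities on Damek--Ricci spaces.
\item In higher rank, balls are not all isoperimetric by Theorem \ref{class}. Theorem \ref{sharpweak} shows that they lose at most a factor $2$, whatever the dimension and the rank.
\end{enumerate}

\subsection{Structure of the proof}
Theorem \ref{main} follows from an integral inequality on the boundary of a minimizer (Lemma \ref{key}) and a pointwise sign. Theorem \ref{class} then follows by comparing the perimeter of balls with the Jacobian of the exponential map (Lemma \ref{jac}). Theorem \ref{sharpweak} is independent of these. It combines a transport estimate with a volume estimate (Lemmas \ref{knothe} and \ref{volume}), and it implies Theorem \ref{HPW}.

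\section{Reduction of Theorem \ref{main} to a second variation estimate}\label{reduction}

In this section and the next, $M$ is a Damek--Ricci space, $k=\dim\mathfrak v$ and $l=\dim\mathfrak z$. Since $k$ is even, $N=k+l+1\ge4$. We use the following facts from \cite{DR} and \cite[Chapter 4]{BTV}.

The sectional curvature of $M$ lies in $[-1,0]$. For any $o\in M$, put $r=d(o,\cdot)$ and $\theta=r^{-1}\exp_o^{-1}$, a map from $M\setminus\{o\}$ to the unit sphere of $T_oM$. Then $d\mu=\Theta(r)\,dr\,d\theta$ with $\Theta(r)=2^k\sinh^k\frac r2\,\sinh^lr$. Consequently
\begin{equation}\label{harm}
\Delta r=m(r):=\frac{\Theta'(r)}{\Theta(r)}=\frac k2\coth\frac r2+l\coth r .
\end{equation}

Let $D$ be the Levi-Civita connection, with curvature $R(Y,Z)=[D_Y,D_Z]-D_{[Y,Z]}$. Put $X=\nabla r$, and let $S=DX$ be the Hessian of $r$. Then $SX=0$, and Hessian comparison gives
\begin{equation}\label{hess}
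r^{-1}\le S\le\coth r\qquad\text{on }X^\perp .
\end{equation}

In a homogeneous Riemannian manifold, isoperimetric sets exist for every volume and are bounded \cite[Chapter 4]{Ri}. Such a set $E$ has a representative whose boundary is the closure of a smooth hypersurface $\Sigma$ of constant mean curvature $h$. The set $\partial E\setminus\Sigma$ is compact, and is either empty or of Hausdorff dimension at most $N-8$ \cite{Mor}. Once $o$ is chosen, we remove it from $\Sigma$ if it lies there.

Let $\nu$ be the outer unit normal of $\Sigma$, with the convention $h=\dv_\Sigma\nu$. Define on $\Sigma$
\[
c=\ip X\nu,\qquad\sigma=\ip{S\nu}\nu,\qquad K=\ip{R(\nu,X)X}\nu,
\]
\begin{equation}\label{T}
T=3|S\nu|^2-m\sigma-\sigma^2+K-c^2|d\theta(\nu)|^2 .
\end{equation}

\begin{lem}\label{key}
If $E$ is isoperimetric, there is $o\in M$ such that $T\in L^1(\Sigma)$ and $\int_\Sigma T\ge0$.
\end{lem}

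\begin{proof}[Proof that Lemma \ref{key} implies Theorem \ref{main}]
Clearly $T=0$ where $\nu=\pm X$. At all other points $\sigma>0$ by \eqref{hess}, and we claim that $T<0$ there.

Suppose first that $(k,l)\ne(2,1)$, so that $\frac k2+l\ge3$. Then $m>3\coth r$ by \eqref{harm}. Since $K\le0$ and $|S\nu|^2\le\sigma\coth r$, we get
\[
T\le(3\coth r-m)\,\sigma<0 .
\]

If $(k,l)=(2,1)$, then $M$ is the complex hyperbolic plane. On $X^\perp$, the operator $R(\cdot,X)X$ has the eigenvalue $-\frac14$ twice and the eigenvalue $-1$ once, with eigenspaces parallel along the geodesics from $o$. The corresponding eigenvalues of $S$ are $a=\frac12\coth\frac r2$ and $b=\coth r$. They satisfy $a<b<2a$ and $m=2a+b$. Let $x$ and $y$ be the squared lengths of the components of $\nu$ in the two eigenspaces, so that $x+y=1-c^2$. Solving the Jacobi equation gives
\[
|d\theta(\nu)|^2=\frac{x}{4\sinh^2(r/2)}+\frac{y}{\sinh^2r}=|S\nu|^2+K .
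\]
This quantity is at most $a^2(1-c^2)$, while $\sigma\ge a(1-c^2)$. Hence
\[
T=2|S\nu|^2-m\sigma+\big[(1-c^2)|d\theta(\nu)|^2-\sigma^2\big]\le(2b-m)\sigma=(b-2a)\sigma<0 .
\]

The claim and Lemma \ref{key} give $\nu=\pm X$ everywhere on $\Sigma$. So $r$ is constant on each component of $\Sigma$, and $m(r)=|h|$ there. As $m$ is injective, all of $\partial E$ lies in a single sphere centred at $o$. Since $E$ is bounded and has positive measure, it is the ball enclosed by that sphere. Conversely, isoperimetric sets of every volume exist and balls of equal volume are congruent, so every ball is isoperimetric.
\end{proof}

\section{Proof of Lemma \ref{key} via a divergence identity}\label{identity}

Let $A=D\nu$ be the shape operator of $\Sigma$, and put $q=|A|^2+\Ric(\nu,\nu)$. The next lemma says that the singular set can be ignored. It is standard, and we prove it in the Appendix.

\begin{lem}\label{sing}
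For every choice of $o$, the following statements hold.
\begin{enumerate}[(a)]
\item The functions $|A|$ and $1/r$ belong to $L^2(\Sigma)$.
\item If $u\in C^\infty(\Sigma)$ is bounded, $\nabla_\Sigma u\in L^2$ and $\int_\Sigma u=0$, then $\int_\Sigma(|\nabla_\Sigma u|^2-qu^2)\ge0$.
\item If $F\in L^2$ is a smooth tangent field on $\Sigma$ with $\dv_\Sigma F\in L^1$, then $\int_\Sigma\dv_\Sigma F=0$.
\end{enumerate}
\end{lem}

We will apply (b) to the components of the $T_oM$-valued function $u=c\,\theta$.

\subsection{Choice of the centre}
Consider the function
\[
o\longmapsto\int_E\log\Theta(d(o,x))\,d\mu(x).
\]
It is of class $C^1$, because $m(r)=O(1/r)$ as $r\to0$, and its gradient at $o$ is $-\int_Em(r)\,\theta\,d\mu$. It tends to $+\infty$ at infinity, because $E$ is bounded. We let $o$ be a minimum point.

The components $\theta_i$ of $\theta$ in an orthonormal basis of $T_oM$ satisfy $X\theta_i=0$. The fields $\theta_iX$ are bounded, and smooth away from $o$. So the divergence theorem gives
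\begin{equation}\label{mean}
\int_\Sigma c\,\theta_i=\int_E\dv(\theta_iX)\,d\mu=\int_Em(r)\,\theta_i\,d\mu=0 .
\end{equation}

\subsection{The energy of $\theta$}
The identity $\Delta_xd(o,x)=m(d(o,x))$ holds for all $o\neq x$. Differentiating it in $o$ gives $\Delta\theta=m'(r)\,\theta$. Since $|\theta|=1$, we obtain $|d\theta|^2=-\ip\theta{\Delta\theta}=-m'$. Therefore
\begin{equation}\label{energy}
|\nabla_\Sigma u|^2=|\nabla_\Sigma c|^2+c^2|\nabla_\Sigma\theta|^2=|\nabla_\Sigma c|^2-m'c^2-c^2|d\theta(\nu)|^2 .
\end{equation}

\subsection{The identity}
Let $V=X-c\nu$ and $W=S\nu-\sigma\nu$ be the tangential parts of $X$ and $S\nu$. We claim that
\begin{equation}\label{id}
|\nabla_\Sigma u|^2-q|u|^2=T+\dv_\Sigma F,\qquad F=c\,(AV-W)+\sigma V .
\end{equation}

Let $(e_i)$ be an orthonormal basis of $T_x\Sigma$, and write $\ip SA=\sum_i\ip{Se_i}{Ae_i}$ and $\tau=\ip{(D_\nu S)\nu}\nu$. Differentiating $c$ and $V$ gives
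\begin{equation}\label{first}
\nabla_\Sigma c=AV+W,\qquad(D_{e_i}V)^\top=(Se_i)^\top-cAe_i,\qquad\dv_\Sigma V=m-\sigma-hc .
\end{equation}
As $h$ is constant, the Codazzi equation yields
\[
\dv_\Sigma(AV)=\Ric(V,\nu)+\ip SA-c|A|^2 .
\]
Next, we have the commutation rule
\begin{equation}\label{comm}
(D_YS)Z-(D_ZS)Y=R(Y,Z)X .
\end{equation}
Together with $\tr S=m(r)$, it gives
\[
\sum_i\ip{(D_{e_i}S)\nu}{e_i}=\sum_i\ip{(D_\nu S)e_i}{e_i}+\Ric(X,\nu)=m'c-\tau+\Ric(X,\nu).
\]
Hence
\[
\dv_\Sigma W=m'c-\tau+\Ric(X,\nu)+\ip SA-h\sigma .
\]
Subtracting, we find $\dv_\Sigma(AV-W)=-qc-m'c+\tau+h\sigma$. By \eqref{first},
\[
\ip{\nabla_\Sigma c}{AV-W}=|\nabla_\Sigma c|^2-2\ip{AV}W-2|W|^2 .
\]
It follows that
\begin{equation}\label{div1}
\begin{split}
\dv_\Sigma\big(c\,(AV-W)\big)={}&|\nabla_\Sigma c|^2-qc^2-m'c^2-2|W|^2\\
&+c\tau+hc\sigma-2\ip{AV}W .
\end{split}
\end{equation}

Taking $Z=X$ in \eqref{comm} and using $SX=0$, we get the Riccati equation $D_XS=-S^2-R(\cdot,X)X$. Since $V=X-c\nu$, the derivative of $\sigma$ along $V$ is
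\[
V\sigma=\ip{(D_VS)\nu}\nu+2\ip{AV}{S\nu}=-|S\nu|^2-K-c\tau+2\ip{AV}W .
\]
By \eqref{first} again,
\begin{equation}\label{div2}
\begin{split}
\dv_\Sigma(\sigma V)={}&-|S\nu|^2-K+m\sigma-\sigma^2\\
&-c\tau-hc\sigma+2\ip{AV}W .
\end{split}
\end{equation}
The second lines of \eqref{div1} and \eqref{div2} cancel. As $|W|^2=|S\nu|^2-\sigma^2$, we are left with
\[
\dv_\Sigma F=|\nabla_\Sigma c|^2-qc^2-m'c^2-3|S\nu|^2+m\sigma+\sigma^2-K .
\]
In view of \eqref{energy} and \eqref{T}, this is \eqref{id}.

\subsection{Conclusion}
On the bounded set $\Sigma$, both $|\nabla_\Sigma u|$ and $|F|$ are $O(|A|+1/r)$, and $T=O(1/r^2)$. By Lemma \ref{sing}(a), $\nabla_\Sigma u$ and $F$ lie in $L^2$, while $q$ and $T$ lie in $L^1$. Then $\dv_\Sigma F\in L^1$ by \eqref{id}. Parts (b) and (c) of Lemma \ref{sing}, together with \eqref{mean}, now give
\[
0\le\int_\Sigma\big(|\nabla_\Sigma u|^2-q|u|^2\big)=\int_\Sigma T .
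\]
This proves Lemma \ref{key}, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{class}}\label{converse}

That (b) implies (a) is Theorem \ref{main} together with the classical isoperimetric theorem in constant curvature. From now on we assume (a). We fix $o\in M$, write $d$ for $d(o,\cdot)$, and put $P(t)=\nor{\partial B(o,t)}$. The diameter of $M$ is $d_0\le\infty$.

\subsection{Tools from sub-Riemannian geometry}\label{tools}
By homogeneity, $M$ is complete and equiregular. Let $\exp:T_o^*M\to M$ be its exponential map, and let $|\lambda|$ be the norm of the restriction of $\lambda\in T^*_oM$ to $\mathcal V_o$. We need three known facts.
\begin{enumerate}[(i)]
\item One has $|\nabla d|=1$ almost everywhere. Indeed, for a Lipschitz function, $|\nabla f|$ agrees almost everywhere with the pointwise Lipschitz constant (\cite[Theorem 6.1]{Ch} and \cite[Section 11]{HK}). The coarea formula \cite{Mi} then gives
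\begin{equation}\label{coarea}
\Gamma(t)=\int_0^tP(s)\,ds .
\end{equation}
\item A point $x\neq o$ is called \emph{smooth} if it is joined to $o$ by a unique minimizing curve, and this curve is $\exp(s\lambda)$, $0\le s\le t$, with $|\lambda|=1$ and $t\lambda$ a regular point of $\exp$. Smooth points form an open dense set, on which $d$ is smooth. Moreover $d(\exp\xi)=|\xi|$ for $\xi$ near $t\lambda$, and $\nabla d$ is the velocity of the minimizing curves \cite[Chapter 11]{ABB}.
\item In privileged coordinates at $o$, with weights $w_j$ and dilations $\delta_t$, the $j$-th coordinate is $O(d^{w_j})$. For small $t$, $\Gamma(t)$ is comparable to $t^Q$, where $Q=\sum_j w_j$. If $(X_i)$ is a local orthonormal frame of $\mathcal V$, the fields $t(\delta_{1/t})_*X_i$ converge smoothly, as $t\to0$, to their nilpotent approximations $\widehat X_i$ \cite{Be}.
\end{enumerate}
Let $\mathcal J\geq0$ be the Jacobian of $\exp$ with respect to $\mu$ and a Lebesgue measure on $T_o^*M$. For $|\lambda|=1$, put $\Theta_\lambda(t)=t^{N-1}\mathcal J(t\lambda)$.

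\begin{lem}\label{jac}
Let $\gamma(t)=\exp(t\lambda)$, $0\le t\le t_1$, with $|\lambda|=1$, be the minimizing curve from $o$ to a smooth point. Then $\Theta_\lambda>0$ on $(0,t_1]$, and $P$ is a positive multiple of $\Theta_\lambda$ on that interval.
\end{lem}

\begin{proof}
Let $t_0\ge0$ be minimal with $\Theta_\lambda>0$ on $(t_0,t_1]$. Each $\gamma(t)$ with $t_0<t\le t_1$ is smooth, since a second minimizer to $\gamma(t)$ would extend to a second minimizer to $\gamma(t_1)$. By (ii), near such a point $\nabla d$ is the image under $\exp$ of the field $\xi/|\xi|$, whose Euclidean divergence is $(N-1)/|\xi|$. Therefore
\[
m(t):=\Delta d(\gamma(t))=\Theta_\lambda'(t)/\Theta_\lambda(t).
\]

Let $\phi$ be a test function supported in the set of smooth points, and put $E_{t,\varepsilon}=\{d<t+\varepsilon\phi\}$. For small $\varepsilon$, the horizontal unit normal of this set differs from $\nabla d$ by $O(\varepsilon)$ on the support of $\phi$. So their scalar product is $1+O(\varepsilon^2)$. The divergence theorem for $\nabla d$ then gives, locally uniformly in $t$,
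\begin{equation}\label{var}
\nor{\partial E_{t,\varepsilon}}-P(t)=\int\big(1_{E_{t,\varepsilon}}-1_{B(o,t)}\big)\,\Delta d\,d\mu+O(\varepsilon^2).
\end{equation}
Since $B(o,t)$ is isoperimetric, the Lagrange multiplier rule shows that $\Delta d=m(t)$ at all smooth points at distance $t$ from $o$.

Now fix $\bar t\in(t_0,t_1)$, and take $\phi\ge0$ supported near $\gamma(\bar t)$ and positive at that point. For $s,t$ near $\bar t$, put $v=\Gamma(s)-\Gamma(t)$, which is small by \eqref{coarea}. There is $\varepsilon=O(|v|)$ with $\mu(E_{t,\varepsilon})=\Gamma(s)$. Since $B(o,s)$ is isoperimetric, \eqref{var} gives
\[
P(s)\le P(t)+m(t)\,v+O(v^2).
\]
The same holds with $s$ and $t$ exchanged. Hence $P$ is continuous on $(t_0,t_1)$, and then, by \eqref{coarea}, it is differentiable with $P'=mP$. So $P$ is a multiple of $\Theta_\lambda$ on $(t_0,t_1)$. By (ii) we may slightly increase $t_1$, so this also holds at $t_1$.

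For $0<t<d_0$, the ball $B(o,t)$ and its complement have positive measure, so $P(t)>0$. In particular the multiple is positive. If $t_0>0$, then $\Theta_\lambda(t_0)=0$, and lower semicontinuity of the perimeter would give $P(t_0)=0$. Thus $t_0=0$.
\end{proof}

\subsection{$M$ is Riemannian}
By (iii), the $j$-th coordinate of $\exp(t\xi)$ is $O(|t|^{w_j})$ for every $\xi$. By Taylor's formula, $\Psi_t(\xi)=\delta_{1/t}\exp(t\xi)$ is therefore smooth in $(t,\xi)$ up to $t=0$.

The curve $s\mapsto\exp(s\xi)$ has velocity $\sum_i(\xi(X_i)+O(s))X_i$. So $\Psi_0(\xi)$ is the image of the origin under the time-one flow of $\sum_i\xi(X_i)\widehat X_i$. In particular, it depends only on $\xi|_{\mathcal V_o}$.

Suppose that $\mathcal V\ne TM$. Then the Jacobian of $\Psi_0$ vanishes, and that of $\Psi_t$ is $O(t)$. This means $t^N\mathcal J(t\lambda)=O(t^{Q+1})$, that is, $\Theta_\lambda(t)=O(t^Q)$. Lemma \ref{jac} and \eqref{coarea} give $\Gamma(t)=O(t^{Q+1})$, which contradicts (iii).

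\subsection{Identification of $M$}
Now $\Theta_\lambda$ is the usual volume density in polar coordinates, normalized by $\Theta_\lambda(t)\sim t^{N-1}$ as $t\to0$. By Lemma \ref{jac}, it is independent of $\lambda$ for small $t$. Homogeneous metrics are analytic, so $\Theta_\lambda=\Theta$ is independent of $\lambda$ for all $t$. In other words, the universal cover $\widetilde M$ is harmonic. By \cite{Heb}, a simply connected homogeneous harmonic manifold is, up to scaling, flat, rank one symmetric or Damek--Ricci.

Since smooth points are dense, Lemma \ref{jac} gives $P=|S^{N-1}|\,\Theta>0$ on $(0,d_0)$. Let $t(\lambda)\le d_0$ be the cut time in the direction $\lambda$. For $t<d_0$ we have
\[
|S^{N-1}|\int_0^t\Theta\,ds=\Gamma(t)=\int_{S^{N-1}}\int_0^{\min(t,t(\lambda))}\Theta\,ds\,d\lambda .
\]
As $t(\lambda)$ is continuous, $t(\lambda)=d_0$ for every $\lambda$. If $d_0=\infty$, then $\exp$ is a diffeomorphism, so $M=\widetilde M$ and (b) holds.

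Finally, let $d_0<\infty$. If $N=1$, then $M$ is a circle, so assume $N\ge2$. Let $n\ge0$ be the order of vanishing of $\Theta$ at $d_0$. As $t\to d_0$, the complement of $B(o,t)$ has perimeter comparable to $(d_0-t)^n$ and measure comparable to $(d_0-t)^{n+1}$. It is isoperimetric, and in a compact manifold the least perimeter enclosing a small volume $v$ is comparable to $v^{(N-1)/N}$. Hence $n=N-1$. In Heber's list, only the round sphere has a first conjugate point of multiplicity $N-1$. So $\widetilde M$ is the sphere of diameter $d_0$. It has the same volume as $M$, and therefore $M=\widetilde M$. This proves Theorem \ref{class}.

\section{The higher rank case}\label{rank}

Let $M$ be as in Theorem \ref{sharpweak}. By the Iwasawa decomposition, we may regard it as a simply connected solvable Lie group with a left-invariant metric. Define a vector $\eta$ in its Lie algebra $\mathfrak s\cong\R^N$ by
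\[
\ip\eta Y=\dv Y=-\tr\ad Y\qquad\text{for left-invariant }Y,
\]
and put $\kappa=|\eta|$. Let $\mathbb B$ be the open unit ball of $\mathfrak s$.

\begin{lem}\label{knothe}
Let $\mu(E)<\infty$. Then $\nor{\partial E}\ge\kappa\,\mu(E)$. If $\Lambda>\kappa$ and
\[
\mu(E)\le\int_{\mathbb B}g(y)\,dy,\qquad g(y)=N^N\big(\Lambda-\ip\eta y\big)^{-N},
\]
then $\nor{\partial E}\ge\Lambda\,\mu(E)$.
\end{lem}

The first assertion is known; see \cite{PS}.

\begin{lem}\label{volume}
For every $r>0$,
\[
\Gamma(r)\le r^N\int_{\mathbb B}e^{r\ip\eta y}\,dy\qquad\text{and}\qquad\frac Nr\le\frac{\Gamma'(r)}{\Gamma(r)}\le\frac Nr+\kappa .
\]
\end{lem}

\begin{proof}[Proof that Lemmas \ref{knothe} and \ref{volume} imply Theorem \ref{sharpweak}]
If $N/r\le\kappa$, then \eqref{sw} follows from the first assertion of Lemma \ref{knothe}. Otherwise take $\Lambda=N/r$. Then
\[
g(y)=r^N\big(1-r\ip\eta y/N\big)^{-N}\ge r^Ne^{r\ip\eta y},
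\]
so $\int_{\mathbb B}g\ge\Gamma(r)\ge\mu(E)$, and \eqref{sw} follows again. Small balls show that $1/N$ is optimal. If $\mu(E)=\Gamma(r)$, we have obtained $\nor{\partial E}\ge\max(N/r,\kappa)\,\Gamma(r)\ge\frac12\Gamma'(r)$.
\end{proof}

\subsection{Proof of Lemma \ref{knothe}}
Let $Y$ be a smooth vector field with $|Y|\le1$ and $\dv Y$ bounded below. Then $\int|f|\dv Y\,d\mu\le\nor{\nabla f}_1$ for $f\in C_c^\infty(M)$. By Fatou's lemma,
\begin{equation}\label{calib}
\int_E\dv Y\,d\mu\le\nor{\partial E}.
\end{equation}
If $\kappa>0$, the choice $Y=\eta/\kappa$ gives the first assertion.

Since $\mathfrak s$ is solvable, it has an orthonormal basis $Y_1,\dots,Y_N$ such that each $\mathfrak s_i=\operatorname{span}(Y_i,\dots,Y_N)$ is a subalgebra containing $\mathfrak s_{i+1}$ as an ideal. The map $x\mapsto e^{x_1Y_1}\cdots e^{x_NY_N}$ is a diffeomorphism from $\R^N$ to $M$. Right multiplication by $e^{tY_i}$ fixes $x_1,\dots,x_{i-1}$ and adds $t$ to $x_i$. Hence
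\begin{equation}\label{tri}
Y_i=\partial_i+\sum_{j>i}a_{ij}(x)\,\partial_j ,
\end{equation}
and in particular $d\mu=dx$.

Assume $\mu(E)>0$, and let $E'\subseteq E$ be compact with $\mu(E')<\mu(E)$. Adding a multiple of a Gaussian to a cut-off function, we obtain a smooth $\phi>0$ with $\phi\ge1$ on $E'$ and $\int\phi\,dx=\int_{\mathbb B}g$. Let $\psi:\R^N\to\mathbb B$ be the Knothe map \cite{Kn} from $\phi\,dx$ to $g\,dy$, which matches the successive conditional distribution functions. It is smooth, $\psi_i$ depends only on $x_1,\dots,x_i$, and
\[
\partial_i\psi_i>0,\qquad g(\psi)\prod_i\partial_i\psi_i=\phi .
\]
Put $Y=\sum_i\psi_iY_i$, so that $|Y|<1$. By \eqref{tri} and the inequality of arithmetic and geometric means,
\[
\dv Y=\sum_i\partial_i\psi_i+\ip\eta\psi\ge\phi^{1/N}\big(\Lambda-\ip\eta\psi\big)+\ip\eta\psi .
\]
Thus $\dv Y\ge\Lambda$ on $E'$ and $\dv Y\ge-\kappa$ everywhere. By \eqref{calib},
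\[
\nor{\partial E}\ge\Lambda\mu(E')-\kappa\mu(E\setminus E').
\]
We conclude by letting $\mu(E')\to\mu(E)$.

\subsection{Proof of Lemma \ref{volume}}
Suppose first that $M$ is a Damek--Ricci space or an irreducible symmetric space of non-compact type. For a unit vector $v$, the Jacobian of the Riemannian exponential map at $tv$ has the form
\[
j(tv)=\prod_i\frac{\sinh(a_it)}{a_it},\qquad a_i=a_i(v)>0 .
\]
We claim that
\begin{equation}\label{roots}
\sum_ia_i\le\kappa,\qquad\frac N2\sum_ia_i^2\le\kappa^2 .
\end{equation}
Both inequalities are invariant under scaling of the metric.

For a Damek--Ricci space, $\sum a_i=\frac k2+l=\kappa$. Both $\frac N2$ and $\sum a_i^2=\frac k4+l$ are at most $\kappa$, so \eqref{roots} holds.

For a symmetric space we use the metric given by the Killing form of the Lie algebra $\mathfrak g$ of its isometry group, and the standard notation $\mathfrak a$, $\mathfrak m$, $m_\alpha$ and $2\rho=\sum_{\alpha>0}m_\alpha\alpha$. We may take $v$ in the closed positive chamber of $\mathfrak a$. The $a_i$ are the non-zero numbers $\alpha(v)$, $\alpha>0$, each repeated $m_\alpha$ times. Hence $\sum a_i=2\rho(v)\le|2\rho|=\kappa$ and $\sum a_i^2=\frac12$. It remains to show that $\kappa^2\ge N/4$.

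Extend $\mathfrak a$ to a Cartan subalgebra by a maximal abelian subalgebra of $\mathfrak m$, and order the roots compatibly. The half-sum of the positive roots of $\mathfrak g_{\mathbb C}$ is then the orthogonal sum of $\rho$ and the half-sum $\rho_{\mathfrak m}$ for $\mathfrak m_{\mathbb C}$. The strange formula of Freudenthal and de Vries \cite{FV} gives $|\rho|^2+|\rho_{\mathfrak m}|^2=\dim\mathfrak g/24$. The same formula for $[\mathfrak m,\mathfrak m]$ gives $|\rho_{\mathfrak m}|^2\le\dim\mathfrak m/24$, because on $i\mathfrak m$ the Killing form of $\mathfrak g_{\mathbb C}$ dominates that of $\mathfrak m_{\mathbb C}$. Finally, $\dim\mathfrak g-\dim\mathfrak m=2N-\dim\mathfrak a$ and $\dim\mathfrak a\le N/2$. So
\[
\kappa^2=4|\rho|^2\ge\frac{2N-\dim\mathfrak a}6\ge\frac N4,
\]
and \eqref{roots} is proved.

Put $x_i=a_it$ and $y_i=x_i\coth x_i-1>0$. Then $y:=\sum_i y_i=t\,\partial_t\log j(tv)$. We claim that
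\begin{equation}\label{quad}
y^2+Ny\le(\kappa t)^2 .
\end{equation}
Since $x^2\coth^2x\le x^2+1$, we have $y_i^2+2y_i\le x_i^2$. If $y^2\le\frac N2\sum y_i^2$, then \eqref{quad} follows from the second inequality in \eqref{roots}, because
\[
y^2+Ny\le\frac N2\sum_i(y_i^2+2y_i)\le\frac N2\sum_ix_i^2 .
\]
Otherwise we use the first inequality in \eqref{roots}, together with Jensen's inequality for the convex function $s\mapsto\sqrt{1+2/s}$ and the weights $y_i/y$:
\[
\kappa t\ge\sum_iy_i\sqrt{1+\frac2{y_i}}\ge y\sqrt{1+\frac{2y}{\sum_iy_i^2}}\ge\sqrt{y^2+Ny}.
\]

Let $\Phi_N(x)$ be the mean of $e^{x\omega_1}$ over $\omega\in S^{N-1}$, and put $z(x)=x\Phi_N'(x)/\Phi_N(x)$. The equation $\Phi_N''+\frac{N-1}x\Phi_N'=\Phi_N$ becomes
\[
xz'=x^2-(N-2)z-z^2 .
\]
Moreover $\Phi_N(x)=\prod_n(1+x^2/b_n^2)$, where the $b_n$ are the positive zeros of the Bessel function $J_{N/2-1}$. Hence $z/x^2=\sum_n2/(x^2+b_n^2)$ is decreasing, that is, $xz'\le2z$. It follows that $z^2+Nz\ge x^2$. Comparing with \eqref{quad}, we get $y\le z(\kappa t)$. We integrate this inequality, and also note that $y\le\kappa t$ by \eqref{quad}. The result is
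\begin{equation}\label{factor}
j(tv)\le\Phi_N(\kappa t),\qquad0\le\partial_t\log j(tv)\le\kappa .
\end{equation}

In general, $M$ is a product of factors of the above kinds and a Euclidean factor, on which $j=1$ and $\eta=0$. Its Jacobian $j$ is the product of the Jacobians of the factors, and $\eta$ is the orthogonal sum of their vectors. By \eqref{factor}, $j(\xi)$ is at most the average of $e^{\ip\eta\xi}$ under independent rotations of the components of $\xi$. By the Cauchy--Schwarz inequality, we also have $0\le\partial_r\log j(r\xi)\le\kappa|\xi|$. Since $\Gamma(r)=r^N\int_{\mathbb B}j(r\xi)\,d\xi$ and $\mathbb B$ is invariant under those rotations, both assertions of Lemma \ref{volume} follow.

\section{Deduction of the uncertainty inequalities}\label{uncertainty}

We prove Theorem \ref{HPW}. For $0<s<\max|f|$, let $A_s=\{|f|>s\}$ and define $r_s$ by $\Gamma(r_s)=\mu(A_s)$. Theorem \ref{sharpweak} gives
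\begin{equation}\label{level}
N\mu(A_s)\le r_s\nor{\partial A_s}.
\end{equation}

By Lemma \ref{volume}, $\Gamma(t)\le(t/r_s)^N\Gamma(r_s)$ for $t\le r_s$. Since $w$ is admissible,
\[
\int_{A_s}w^\alpha d\mu\ge\int_0^{r_s}\alpha t^{\alpha-1}\big(\Gamma(r_s)-\Gamma(t)\big)\,dt\ge\frac N{N+\alpha}\,r_s^\alpha\,\mu(A_s).
\]
Combining this with \eqref{level}, we get
\[
\mu(A_s)\le\Big(\frac{N+\alpha}{N^{\alpha+1}}\Big)^{\frac1{\alpha+1}}\nor{\partial A_s}^{\frac\alpha{\alpha+1}}\Big(\int_{A_s}w^\alpha d\mu\Big)^{\frac1{\alpha+1}} .
\]
We integrate in $s$ and apply H\"older's inequality and the coarea formula. This gives \eqref{L1}.

For \eqref{Lp}, put $p'=p/(p-1)$ and $\varrho(x)=\Gamma^{-1}\big(\mu(|f|>|f(x)|)\big)$. Then $\varrho=r_s$ on $\{|f|=s\}$. By \eqref{level}, the coarea formula and H\"older's inequality,
\begin{align*}
N\nor f_p^p&\le\int ps^{p-1}r_s\nor{\partial A_s}\,ds=p\int\varrho\,|f|^{p-1}|\nabla f|\,d\mu\\
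&\le p\nor{\nabla f}_p\Big(\int\varrho^{p'}|f|^p\,d\mu\Big)^{1/p'} .
\end{align*}
It remains to replace $\varrho$ by $w$. On $A_s$ we have $\varrho\le r_s$. For $0<t<r_s$, let $s'$ be the least number with $\mu(|f|>s')\le\Gamma(t)$. Then $\{\varrho\le t\}=\{|f|\ge s'\}$ is contained in $A_s$ and has measure at least $\Gamma(t)$. Hence
\[
\mu(A_s\cap\{\varrho\le t\})\ge\mu(A_s\cap\{w\le t\})\qquad\text{for all }t>0 .
\]
This implies $\int_{A_s}\varrho^{p'}d\mu\le\int_{A_s}w^{p'}d\mu$. Integration against $ps^{p-1}ds$ completes the proof of \eqref{Lp}.

In $\R^N$ with $w=|x|$, equality holds in \eqref{Lp} for $f=e^{-|x|^{p'}}$, and it holds in \eqref{L1} in the limit as $f$ approaches the characteristic function of a ball. On $M$, take $w=d(o,\cdot)$, approximate these extremals by test functions, and concentrate them at $o$ in normal coordinates. This shows that both constants are optimal.

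\section{Constants and remaining cases}\label{final}

The last section of \cite{DT} introduces the best constant $C_M$ in \eqref{weak}, and suggests that it may be easier to estimate than to describe the isoperimetric sets. Our results bear this out. We have $C_M=1/N$ on every symmetric space of non-compact type, although in higher rank we do not determine the minimizers. Nor do we determine them in the projective spaces. In both cases, Theorem \ref{class} shows that balls fail to be minimizers for some volumes.

\appendix

\section{Proof of Lemma \ref{sing}}

We follow the usual cut-off argument; compare \cite{SZ}. The second variation formula for volume-preserving deformations \cite{BCE} gives
\begin{equation}\label{stab}
\int_\Sigma\big(|\nabla_\Sigma u|^2-qu^2\big)\ge0
\end{equation}
for Lipschitz functions $u$ with compact support in $\Sigma$ and mean zero. By the monotonicity formula, $\Sigma\cap B(x,t)$ has area $O(t^{N-1})$, uniformly in $x$. Since $N-1\ge3$, this gives $1/r\in L^2(\Sigma)$.

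The compact set $Z=\partial E\setminus\Sigma$ consists of the singular points and possibly $o$. As $N\geq4$, its $(N-3)$-dimensional Hausdorff measure is zero. Cover $Z$ by finitely many balls $B(x_i,t_i)$ with $x_i\in Z$ and $\sum_it_i^{N-3}<1/n$. Put
\[
\zeta_n=\min\Big\{1,\ \min_i\big(d(x_i,\cdot)/t_i-1\big)_+\Big\}.
\]
Then $\zeta_n$ has compact support in $\Sigma$, and it equals $1$ on any given compact subset of $\Sigma$ for large $n$. Moreover $\int_\Sigma|\nabla_\Sigma\zeta_n|^2=O(1/n)$. Fix also $\chi\in C_c^\infty(\Sigma)$ with $\int_\Sigma\chi=1$.

\emph{(a)} Apply \eqref{stab} to $\zeta_n-(\int_\Sigma\zeta_n)\chi$. These functions are bounded in $W^{1,2}(\Sigma)$ and tend to $1$ outside the support of $\chi$. Since $\Ric$ is bounded, Fatou's lemma gives $|A|\in L^2(\Sigma)$.

\emph{(b)} Apply \eqref{stab} to $u_n=\zeta_nu-(\int_\Sigma\zeta_nu)\chi$. We have $u_n\to u$ pointwise and boundedly, and $\nabla_\Sigma u_n\to\nabla_\Sigma u$ in $L^2$. Since $q\in L^1$ by (a), we can pass to the limit.

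\emph{(c)} We have $\int_\Sigma\zeta_n\dv_\Sigma F=-\int_\Sigma\ip{\nabla_\Sigma\zeta_n}F$. The right side tends to $0$ by the Cauchy--Schwarz inequality, and the left side tends to $\int_\Sigma\dv_\Sigma F$.

\end{document}
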